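\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\car}{\curvearrowright}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Measure equivalence rigidity in rank one]{Measure equivalence rigidity for rank one lattices via automatic integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

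\begin{abstract}
Let $G$ be the isometry group of a non-compact rank one symmetric space of dimension at least three. We prove that every countable group which is measure equivalent to a lattice in $G$ is, modulo a finite normal subgroup, a lattice in $G$. This extends Furman's theorem from higher rank to all non-compact simple Lie groups except ${\rm PSL}_2(\mathbb R)$, where it is false. For real hyperbolic spaces it removes the integrability hypothesis from a theorem of Bader, Furman and Sauer. The main new ingredient is that integrability is automatic: if $\Gamma$ is finitely presented and non-amenable, $\beta_1^{(2)}(\Gamma)=0$ and $H^2(\Gamma,\ell^1\Gamma)=0$, then every measure equivalence cocycle from $\Gamma$ to a hyperbolic group is cohomologous to an integrable one. We deduce orbit equivalence and von Neumann algebra rigidity results for all free ergodic probability measure preserving actions of these lattices.
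\end{abstract}

\maketitle

\section{Introduction}

Gromov's notion of measure equivalence \cite{Gr93} is modelled on the relation between two lattices of one locally compact group. Countable groups $\Gamma$ and $\Lambda$ are {\it measure equivalent} if they have commuting measure preserving actions on a non-zero standard $\sigma$-finite measure space $(\Omega,m)$, each with a fundamental domain of finite measure. Such a space is called an {\it ME coupling}. Equivalently, the two groups have free ergodic probability measure preserving (pmp) actions which are stably orbit equivalent \cite{Fu99b}. The basic problem is to decide how much of a group can be read off from its measure equivalence class.

The infinite amenable groups form a single class \cite{OW80}. At the other extreme, Furman deduced from Zimmer's cocycle superrigidity theorem \cite{Zi84} that the class of a lattice in a simple Lie group of higher rank consists, up to finite groups, of the lattices in that Lie group \cite{Fu99a}. Rigidity theorems of this strength are also known for mapping class groups \cite{Ki10} and for ${\rm Out}(\mathbb F_n)$, $n\ge3$ \cite{GH21}. Monod and Shalom showed that the class of a product of negatively curved groups remembers the classes of the factors \cite{MS06}. Drimbe proved an analogous statement for icc groups with positive first $\ell^2$-Betti number and for many wreath products \cite{Dr22}. These factorization theorems lead back to the problem for a single factor, and the most classical factors are the lattices in simple Lie groups of rank one.

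For lattices in ${\rm PSL}_2(\mathbb R)$ there is no analogue of Furman's theorem. Their class contains, for instance, every free product of two infinite amenable groups; see \cite{CGMT21} for more examples. For the other rank one groups, rigidity has been obtained only under an integrability assumption on the coupling. Bader, Furman and Sauer proved it for real hyperbolic lattices in dimension at least three and {\it integrable} couplings \cite{BFS13a}. For ${\rm Sp}(n,1)$ and $F_4^{-20}$ there are cocycle superrigidity theorems for square integrable cocycles \cite{CZ94,FH06}. Integrability is a serious restriction in general, and an orbit equivalence or an isomorphism of von Neumann algebras does not come with any such bound.

Our first main result settles the rank one case for arbitrary couplings. Throughout the paper, $\HH$ denotes a real, complex, quaternionic or octonionic hyperbolic space of real dimension $n\ge 3$. We write $G={\rm Isom}(\HH)$ and denote by $G^\circ$ its identity component.

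\begin{main}\label{A}
Let $\Gamma<G$ be a lattice and let $\Omega$ be an ME coupling of $\Gamma$ with an arbitrary countable group $\Lambda$. Then there is a homomorphism $\rho:\Lambda\to G$ with finite kernel whose image is a lattice.

Moreover, there is a measurable map $\Phi:\Omega\to G$ such that $\Phi(\gamma\lambda\omega)=\gamma\,\Phi(\omega)\,\rho(\lambda)^{-1}$ for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and almost every $\omega\in\Omega$.
\end{main}

Together with Furman's theorem this gives the following.

\begin{mcor}\label{B}
Let $H$ be a connected non-compact simple Lie group with trivial center, not isomorphic to ${\rm PSL}_2(\mathbb R)$. A countable group is measure equivalent to a lattice in $H$ if and only if it has a finite normal subgroup with quotient isomorphic to a lattice in ${\rm Aut}(H)$.
\end{mcor}

By Mostow--Prasad rigidity, it follows that lattices in two rank one simple Lie groups are measure equivalent only if the Lie groups are locally isomorphic. Some of these pairs had been distinguished by the Cowling--Haagerup constant \cite{CZ89} and by $\ell^2$-Betti numbers \cite{Ga02}. Neither invariant separates ${\rm SO}(2k,1)$ from ${\rm SU}(k,1)$ for $k\ge2$.

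Theorem \ref{A} rests on the next result, which does not involve Lie groups. It also applies to measure embeddings, in which the fundamental domain of $\Gamma$ may have infinite measure. The terminology is explained in Section \ref{terminology}.

\begin{main}\label{C}
Let $\Gamma$ be a finitely presented non-amenable group such that $\beta_1^{(2)}(\Gamma)=0$ and $H^2(\Gamma,\ell^1\Gamma)=0$. Then every coupling from $\Gamma$ to a hyperbolic group is integrable.
\end{main}

\begin{example}\label{example}
Let $\Gamma$ be the fundamental group of a closed oriented aspherical smooth manifold of dimension at least three. If $\Gamma$ is hyperbolic, then $H^2(\Gamma,\ell^1\Gamma)=0$ by Lemma \ref{acyclic}. So Theorem \ref{C} applies as soon as $\beta_1^{(2)}(\Gamma)=0$. This holds for torsion-free cocompact lattices in $G^\circ$, whose $\ell^2$-Betti numbers vanish outside the middle degree \cite{Bo85}.
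\end{example}

\begin{remark}
Consider two closed oriented negatively curved manifolds of dimension at least three with vanishing first $\ell^2$-Betti numbers. By Theorem \ref{C}, every ME coupling of their fundamental groups is integrable in both directions. For such manifolds, the integrability hypothesis can therefore be dropped from the proportionality principle for simplicial volume of \cite{BFS13b}.
\end{remark}

We finally turn to group actions. The statement about von Neumann algebras uses the uniqueness of Cartan subalgebras proved by Popa and Vaes \cite{PV14}.

\begin{mcor}\label{D}
Let $\Gamma<G^\circ$ be a lattice, let $\Lambda$ be a countable group, and let $\Gamma\car Z$ and $\Lambda\car Z'$ be free ergodic pmp actions. Assume that the actions are stably orbit equivalent, or that $L^\infty(Z)\rtimes\Gamma\cong L^\infty(Z')\rtimes\Lambda$.

Then there is a homomorphism $\rho:\Lambda\to G$ with finite kernel and lattice image such that the induced pmp actions $G\car (G\times Z)/\Gamma$ and $G\car (G\times Z')/\Lambda$ are isomorphic. Here $\Lambda$ acts on $G$ by right translations through $\rho$.
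\end{mcor}

Let us describe the proofs. In \cite{Dr22}, rigidity is derived from unbounded cocycles into the regular representation. Here it is derived from their absence. A hyperbolic group has a quasi-cocycle with values in $\ell^1$, given by Mineyev's bicombing \cite{Mi01}. Pulling it back through a coupling gives a $1$-cochain on $\Gamma$ which need not be integrable, but whose coboundary is. The vanishing of $H^2(\Gamma,\ell^1\Gamma)$ lets us correct this cochain to a cocycle by an integrable term. The vanishing of $\beta_1^{(2)}(\Gamma)$ makes that cocycle a coboundary. Its primitive tells us how to move the fundamental domain so that only the integrable term remains. This proves Theorem \ref{C}.

Several ingredients of this argument come from earlier work. Bounded cohomology classes of hyperbolic groups were transported through couplings in \cite{MS06,MMS04}, and Lazarovich pulled back Mineyev's bicombing in his work on finite index rigidity \cite{Laz23}. We also use a pruning argument of Benjamini, Lyons and Schramm \cite{BLS99}, a dimension argument in the spirit of \cite{Ga02,PT11}, and the retraction onto the injective hull \cite{Dre84,Lan13}.

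The passage from Theorem \ref{C} to Theorem \ref{A} follows the strategy of \cite{BFS13a,BFS13b}. An integrable coupling transports the fundamental class, and this forces equality in a volume inequality. To treat all rank one spaces together, we use the barycenter method of Besson, Courtois and Gallot \cite{BCG95}, which was adapted to foliations in \cite{BC02} and to measurable cocycles in \cite{Sa23}. The last step, from self-couplings to arbitrary groups, is Furman's argument \cite{Fu99a} in the form given in \cite{BFS13a}. We include proofs of these steps.

\section{Preliminaries}

\subsection{Terminology}\label{terminology}
A {\it coupling from $\Gamma$ to $\Lambda$} is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure preserving actions of $\Gamma$ and $\Lambda$ such that
$$\Omega=\bigsqcup_{\lambda\in\Lambda}\lambda X=\bigsqcup_{\gamma\in\Gamma}\gamma Y$$
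for some measurable sets $X,Y$ with $0<m(X)<\infty$. It is an ME coupling if also $m(Y)<\infty$. Null sets are discarded without further mention. The integral over $X$ of a $\Lambda$-invariant function does not depend on the choice of $X$, and so is invariant under $\Gamma$. The group $\Gamma$ acts on maps defined on $\Omega$ by $(\gamma\xi)(\omega)=\xi(\gamma^{-1}\omega)$.

Fundamental domains for $\Lambda$ correspond to measurable $\Lambda$-equivariant maps $\theta:\Omega\to\Lambda$, by $\theta\mapsto\theta^{-1}(e)$. If $\Lambda$ is finitely generated, with left invariant word metric $d$, we call the coupling {\it integrable} if there is such a map with
\begin{equation}\label{integrable}
\int_X d(\theta(\omega),\theta(\gamma\omega))\,dm(\omega)<\infty\quad\text{ for all }\gamma\in\Gamma.
\end{equation}
The integrand is the word length of the usual cocycle associated with the fundamental domain $\theta^{-1}(e)$.

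Chains are real and finitely supported unless stated otherwise, and $\|\cdot\|_1$ denotes their $\ell^1$-norm.

\subsection{Hyperbolic groups}
We need two theorems of Mineyev.

\begin{theorem}[\cite{Mi01,Mi00}]\label{mineyev}
Let $\Lambda$ be a hyperbolic group.
\begin{enumerate}
\item Suppose that $\Lambda$ acts freely and cocompactly on a connected graph. Then one can assign to each pair of vertices $a,b$ a $1$-chain $q(a,b)$, equivariantly, so that $\partial q(a,b)=b-a$ and
$$\sup_{a,b,c}\|q(a,b)+q(b,c)-q(a,c)\|_1<\infty.$$
\item Let $K$ be the universal cover of a finite aspherical simplicial complex with fundamental group $\Lambda$. There is a constant $C$ such that, for every $k\ge1$, every $k$-cycle $z$ of $K$ bounds a chain of norm at most $C\|z\|_1$.
\end{enumerate}
\end{theorem}

The next lemma combines Poincar\'e duality with a known consequence of this theorem. The argument in degree one is from \cite{AG99}.

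\begin{lemma}\label{acyclic}
Let $M$ be a closed oriented aspherical smooth manifold of dimension $n\ge3$ whose fundamental group $\Gamma$ is hyperbolic. Then $H^2(\Gamma,\ell^1\Gamma)=0$.
\end{lemma}

\begin{proof}
Let $K$ be the universal cover of a triangulation of $M$. By Poincar\'e duality, $H^2(\Gamma,\ell^1\Gamma)\cong H_{n-2}(\Gamma,\ell^1\Gamma)$, and the latter is computed by the complex of summable chains on $K$. So it suffices to show that this complex is exact in every degree $k\ge1$.

Fix a vertex $o$ and put $T_0(v)=q(o,v)$. We define linear maps $T_k$ with $\partial T_k+T_{k-1}\partial={\rm id}$ by induction on $k\ge1$. The cycles $\sigma-T_{k-1}\partial\sigma$, for $\sigma$ a $k$-simplex, have uniformly bounded norm. For $k=1$ this follows from Theorem \ref{mineyev}(1), and for $k\geq 2$ from the previous step. By Theorem \ref{mineyev}(2) they have fillings $T_k\sigma$ of uniformly bounded norm. Thus $T_k$ extends continuously to summable chains for $k\ge1$, which proves exactness for $k\ge2$. For $k=1$ we have $z=\partial T_1z$ for finitely supported cycles, and it remains to approximate a summable $1$-cycle $z$ by such cycles.

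Orient the edges so that $z\ge0$. Enumerate the directed circuits, and subtract in turn the largest multiple of each that keeps the chain non-negative. The remainders converge in $\ell^1$ to a cycle $r\ge0$ whose support contains no directed circuit. Suppose that an edge from $u$ to $v$ lies in this support. Let $A$ be the set of vertices that can be reached from $v$ by directed paths in the support. Then $u\notin A$ and no edge of the support leaves $A$. Hence $\sum_{w\in A}\partial r(w)>0$, a contradiction. So $r=0$.
\end{proof}

For a hyperbolic group $\Lambda$, let $\mathcal M(\Lambda)$ be the set of functions $f:\Lambda\to[0,\infty)$ such that $f(a)+f(b)\ge d(a,b)$ for all $a,b\in\Lambda$.

\begin{lemma}[\cite{Dre84,Lan13}]\label{retraction}
There are a constant $R$ and a Borel $\Lambda$-equivariant map $f\mapsto\bar f$ from $\mathcal M(\Lambda)$ to itself with the following properties: $\|\bar f-\bar g\|_\infty\le\|f-g\|_\infty$ for all $f,g$, and each $\bar f$ takes a value which is at most $R$.
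\end{lemma}

\begin{proof}
Put $f^*(a)=\sup_b\,(d(a,b)-f(b))$. Then $f^*\le f$ and $(f+f^*)/2\in\mathcal M(\Lambda)$. The map $f\mapsto(f+f^*)/2$ is equivariant and does not increase uniform distances. Its iterates $f_k$ decrease to some $\bar f\in\mathcal M(\Lambda)$. Since $2f_{k+1}-f_k=f_k^*\le\bar f^*\le\bar f$, we get $\bar f=\bar f^*$.

It remains to bound the minimum of a function $f\in\mathcal M(\Lambda)$ with $f=f^*$. Choose $a,b$ with $f(a)+f(b)\le d(a,b)+1$. On a geodesic from $a$ to $b$ choose a vertex $v$ with $|d(a,v)-f(a)|\le1$. Then $d(v,b)\le f(b)+1$. If $\delta$ is the constant in the four point condition for $\Lambda$, then for every $c$ we have
\begin{align*}
d(v,c)+d(a,b)&\le\max\{d(v,a)+d(c,b),\ d(v,b)+d(c,a)\}+\delta\\
&\le f(a)+f(b)+f(c)+1+\delta.
\end{align*}
Therefore $f(v)=f^*(v)\le2+\delta$.
\end{proof}

\subsection{Barycenters}
Fix an orientation of $\HH$, with volume form $\vol$, and a point $o\in\HH$. For $\eta\in\partial\HH$ let $B_\eta$ be the Busemann function vanishing at $o$. The visual measure $\nu_s$ is the unique probability measure on $\partial\HH$ invariant under the stabilizer of $s\in\HH$. It is given by $d\nu_s(\eta)=e^{-hB_\eta(s)}d\nu_o(\eta)$, where $h$ is the volume entropy of $\HH$.

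Let $\mathcal P$ be the set of atomless probability measures on $\partial\HH$. For $\mu\in\mathcal P$, the function $\int B_\eta\,d\mu(\eta)$ has positive definite Hessian and a unique critical point $\bary(\mu)$, see \cite{BCG95}. The map $\bary$ is $G$-equivariant and $\bary(\nu_s)=s$. On the tangent space at $\bary(\mu)$, consider the symmetric operators
$$A=\int dB_\eta\otimes dB_\eta\,d\mu(\eta)\quad\text{ and }\quad Q=\int\nabla^2B_\eta\,d\mu(\eta).$$
The following inequality uses $n\ge3$. It is proved in \cite[Appendix B]{BCG95}; for the octonionic plane see \cite{Ru24}.

\begin{theorem}[\cite{BCG95,Ru24}]\label{bcg}
We have $(\det A)^{1/2}\le(\sqrt n/h)^n\det Q$. If equality holds, then $A=\frac1nI$ and $Q=\frac hnI$.
\end{theorem}

\begin{lemma}\label{jacobian}
Let $(\kappa_\zeta)_{\zeta\in Z}$ be a measurable family of probability measures on $\partial\HH$, indexed by a measure space $Z$. Let $W$ be a manifold with corners and $w\mapsto u_w$ a smooth map from $W$ to the unit sphere of $L^2(Z,\mathbb R)$. Assume that $\mu_w=\int_Zu_w(\zeta)^2\kappa_\zeta\,d\zeta$ belongs to $\mathcal P$ for every $w$.

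Then $F(w)=\bary(\mu_w)$ is smooth, and for all $a_1,\dots,a_n\in T_wW$,
$$|F^*\vol(a_1,\dots,a_n)|\le\Big(\frac4{h^2}\sum_{i=1}^n\|du(a_i)\|^2\Big)^{n/2}.$$
If both sides equal $1$, then the vectors $dF(a_i)$ are orthonormal.
\end{lemma}

\begin{proof}
The map $F$ is defined by the equation $\int (dB_\eta)_{F(w)}\,d\mu_w(\eta)=0$, so it is smooth by the implicit function theorem. Differentiate this equation and apply the Cauchy--Schwarz inequality. This gives
$$|\langle Q\,dF(a_i),b\rangle|\le2\|du(a_i)\|\,|A^{1/2}b|\quad\text{ for all }b\in T_{F(w)}\HH.$$
Hence $Q\,dF(a_i)=A^{1/2}v_i$ for a vector $v_i$ with $|v_i|\le2\|du(a_i)\|$. Theorem \ref{bcg}, Hadamard's inequality and the inequality of the means yield
$$|F^*\vol(a_1,\dots,a_n)|=\frac{(\det A)^{1/2}}{\det Q}\,|\det(v_1,\dots,v_n)|\le\Big(\frac1{h^2}\sum_{i=1}^n|v_i|^2\Big)^{n/2}.$$
If both sides in the statement equal $1$, then $A=\frac1nI$, $Q=\frac hnI$, and the $v_i$ are orthogonal of length $h/\sqrt n$. So the vectors $dF(a_i)=\frac{\sqrt n}hv_i$ are orthonormal.
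\end{proof}

We use barycentric simplices as in \cite{LS06}. For $\mu_0,\dots,\mu_n\in\mathcal P$, let $\Vol(\mu_0,\dots,\mu_n)$ be the integral of $\vol$ over the singular simplex
$$(t_0,\dots,t_n)\mapsto\bary\Big(\sum_it_i^2\mu_i\Big/\sum_it_i^2\Big).$$
The function $\Vol$ is alternating and $G^\circ$-invariant. It is a cocycle by Stokes' theorem. It is bounded by Lemma \ref{jacobian}, applied to $Z=\{0,\dots,n\}$ and $u_t=t/|t|$.

\section{Cocycles without integrability assumptions}

In this section $\Gamma$ is a non-amenable group with a finite symmetric generating set $S$, and $\Omega$ is a coupling from $\Gamma$ to a countable group $\Lambda$. We normalize $m(X)=1$ and identify $X$ with the pmp $\Gamma$-space $\Omega/\Lambda$. Subsets of $X$ and functions on $X$ are also regarded as $\Lambda$-invariant subsets of $\Omega$ and functions on $\Omega$. For $D\subset X$, the number $m(D)$ is its measure in $X$, while $\|\cdot\|_p$ is always the norm of $L^p(\Omega)$.

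For a measurable function $\xi$ on $\Omega$ and $p\in\{1,2\}$, define a function on $X$ by
$$|\xi|_p(x)=\Big(\sum_{\lambda\in\Lambda}|\xi(\lambda x)|^p\Big)^{1/p}.$$
Let $\mathcal E_p$ be the $\Gamma$-module of those $\xi$ for which $|\xi|_p$ is finite almost everywhere. Our goal is the following.

\begin{proposition}\label{vanishing}
If $\beta_1^{(2)}(\Gamma)=0$, then $H^1(\Gamma,\mathcal E_1)=0$.
\end{proposition}

We first show that the Poincar\'e inequality survives the removal of a small part of $X$. The pruning argument is adapted from \cite{BLS99}.

\begin{lemma}\label{poincare}
There is a constant $C$ with the following property. For every measurable $D\subset X$ there is $D'\subset X$ such that $m(D')\le Cm(D)$ and
$$\|1_{X\setminus D'}\,\eta\|_p\le C\sum_{s\in S}\|1_{X\setminus D}\,(s\eta-\eta)\|_p\quad\text{ for all }\eta\in L^2(\Omega),\ p\in\{1,2\}.$$
\end{lemma}

\begin{proof}
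By non-amenability there is $\varepsilon>0$ such that, for every finite $F\subset\Gamma$, at least $3\varepsilon|F|$ pairs $(g,s)\in F\times S$ satisfy $sg\notin F$.

Assume first that $\Gamma\car X$ is free. For $U\subset X$ put
$$J(U)=\sum_{s\in S}m(U\setminus s^{-1}U)+\varepsilon\,m(U).$$
The family of sets $U\supset D$ with $J(U)\le J(D)$ is closed under countable increasing unions. So it has an element $U$ which is maximal modulo null sets. Note that $m(U)\le(1+|S|/\varepsilon)m(D)$.

\smallskip\noindent{\bf Claim.} For almost every $x\in X$ and every finite $F\subset\Gamma$ with $Fx\cap U=\emptyset$, at least $\varepsilon|F|$ pairs $(g,s)\in F\times S$ satisfy $sg\notin F$ and $sgx\notin U$.

\smallskip
Otherwise, the claim fails for one set $F$ and all $x$ in a non-null set $W$. By freeness we may shrink $W$ so that the sets $gW$, $g\in F$, are disjoint. For $x\in W$, more than $2\varepsilon|F|$ pairs $(g,s)\in F\times S$ satisfy $sgx\in U$. Adding $FW$ to $U$ therefore removes boundary edges of total measure more than $2\varepsilon|F|m(W)$. It creates boundary edges of measure less than $\varepsilon|F|m(W)$, and it increases the last term of $J$ by $\varepsilon|F|m(W)$. Thus $J(U\cup FW)<J(U)$, contrary to maximality. This proves the claim.

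Let $\varphi=|\eta|^p$. For almost every $y\in Y$ and all $t>0$, the set $\{g\in\Gamma\mid gy\notin U,\ \varphi(gy)>t\}$ is finite, since $\eta\in L^2(\Omega)$. Apply the claim to these sets and integrate over $t$ and $y$. We obtain
$$\varepsilon\int_{\{\omega\notin U\}}\varphi\,dm\le\sum_{s\in S}\int_{\{\omega,\,s\omega\notin U\}}|\varphi(s\omega)-\varphi(\omega)|\,dm(\omega).$$
For $p=1$ this is the required inequality with $D'=U$. For $p=2$, the Cauchy--Schwarz inequality bounds the right side by $2\|1_{X\setminus U}\eta\|_2\sum_s\|1_{X\setminus U}(s\eta-\eta)\|_2$, and the inequality follows again.

In general, take a free pmp action $\Gamma\car Z$ and let $\Lambda$ act trivially on $Z$. Apply the above to the coupling $\Omega\times Z$ and the set $D\times Z$, obtaining $U\subset X\times Z$. Let $D'$ be the set of $x\in X$ over which the fiber of $U$ has measure greater than $1/2$. Then both estimates hold with twice the previous constant.
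\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
We work with complex scalars, since one can take real parts at the end. Let $z:\Gamma\to\mathcal E_1$ be a cocycle. The sets
$$D_k=\{x\in X\mid |z_s|_1(x)>k\text{ for some }s\in S\}$$
decrease to a null set, and $1_{X\setminus D_k}z_s\in L^1(\Omega)\cap L^2(\Omega)$ for $s\in S$.

\smallskip\noindent{\it Approximation by square integrable cocycles.}
The tracial von Neumann algebra $N=L^\infty(X)\rtimes\Gamma$ acts normally on $L^2(\Omega)=\ell^2\Gamma\otimes L^2(Y)$. Indeed, this is the representation induced from the normal representation of $L^\infty(X)$ on $L^2(Y)$. Put $w_s=(1+|z_s|_1)^{-1}z_s\in L^2(\Omega)$. Let $\mathcal H_k$ be the closed $N$-submodule generated by the vectors $1_{D_k}w_s$, $s\in S$.

A vector fixed by a projection of $N$ generates a module whose dimension is at most the trace of that projection. Hence $\dim_N\mathcal H_k\le|S|\,m(D_k)$. The decreasing sequence $(\mathcal H_k)$ thus has trivial intersection, and the orthogonal projections $P_k$ onto $\mathcal H_k^\perp$ converge strongly to the identity.

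Since $P_k$ commutes with $N$, it extends to $\mathcal E_2$ by $P_k\xi=f^{-1}P_k(f\xi)$, where $f\in L^\infty(X)$ is any strictly positive function with $f\xi\in L^2(\Omega)$. The extension commutes with $\Gamma$ and with all measurable functions on $X$. It annihilates $1_{D_k}z_s$, so
$$P_kz_s=P_k(1_{X\setminus D_k}z_s)\in L^2(\Omega)\quad\text{ for all }s\in S.$$
Therefore $P_kz$ is a cocycle with values in $L^2(\Omega)$.

As $\Gamma$ is non-amenable and $\beta_1^{(2)}(\Gamma)=0$, we have $H^1(\Gamma,\ell^2\Gamma)=0$ \cite{BV97}. Non-amenability also bounds $\|\xi\|^2$ by a constant multiple of $\sum_s\|s\xi-\xi\|^2$ on $\ell^2\Gamma$. So $H^1$ vanishes for every multiple of $\ell^2\Gamma$. We obtain $\xi_k\in L^2(\Omega)$ such that $P_kz_s=s\xi_k-\xi_k$ for all $s\in S$.

\smallskip\noindent{\it Convergence of the primitives.}
Fix $j$ and apply Lemma \ref{poincare} to $D_j$ with $p=2$. Then
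$$\|1_{X\setminus D_j'}(\xi_k-\xi_l)\|_2\le C\sum_{s\in S}\|(P_k-P_l)(1_{X\setminus D_j}z_s)\|_2\to0\quad\text{ as }k,l\to\infty.$$
Since $m(D_j')\to0$, there is $\xi\in\mathcal E_2$ such that $|\xi_k-\xi|_2\to0$ in measure on $X$. We also have $|P_kz_s-z_s|_2\to0$ in measure. Hence $z_s=s\xi-\xi$ for all $s\in S$.

\smallskip\noindent{\it The limit belongs to $\mathcal E_1$.}
Put $A_j=\{x\in X\mid|\xi|_2(x)>j\}$ and $\eta=1_{X\setminus A_j}\xi\in L^2(\Omega)$. Outside $D=D_j\cup A_j\cup SA_j$ we have $s\eta-\eta=z_s$, and $\|1_{X\setminus D}z_s\|_1\le j$. Lemma \ref{poincare} with $p=1$ shows that $|\xi|_1$ is finite almost everywhere outside $D'\cup A_j$. The measure of this set tends to $0$ as $j\to\infty$, so $\xi\in\mathcal E_1$.
\end{proof}

\section{Proof of Theorem \ref{C}}

Let $\Gamma$ be as in Theorem \ref{C} and let $\Omega$ be a coupling from $\Gamma$ to a hyperbolic group $\Lambda$.

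\subsection{Step 1} We show that $H^2(\Gamma,L^1(\Omega))=0$.

As a $\Gamma$-module, $L^1(\Omega)$ is $L^1(Y,\ell^1\Gamma)$. Since $\Gamma$ is finitely presented, the trivial module $\mathbb Z$ has a free resolution with finite ranks $r_1,r_2$ in degrees $1,2$ and countable rank in degree $3$. Computed with this resolution, the $2$-cocycles with values in $\ell^1\Gamma$ form a closed subspace $\mathcal Z\subset(\ell^1\Gamma)^{r_2}$. Those with values in $L^1(\Omega)$ form the space $L^1(Y,\mathcal Z)$.

By assumption, the coboundary map $(\ell^1\Gamma)^{r_1}\to\mathcal Z$ is onto. By the open mapping theorem, every element of $\mathcal Z$ has a preimage whose norm is at most a fixed multiple of its own. An element of $L^1(Y,\mathcal Z)$ is the sum of an absolutely convergent series of simple functions. Lifting these term by term gives a primitive in $L^1(Y,\ell^1\Gamma)^{r_1}$.

\subsection{Step 2} We show that the pullback of the bicombing is integrable up to a coboundary.

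Let $T$ be a finite generating set of $\Lambda$, and let $q$ be given by Theorem \ref{mineyev}(1) for the Cayley graph with edge set $\Lambda\times T$. Let $\mathcal C$ be the $\Gamma$-module of all measurable $\Lambda$-equivariant maps $\xi:\Omega\to\ell^1(\Lambda\times T)$. Let $\mathcal C_{\rm int}$ be the submodule defined by $\int_X\|\xi(\omega)\|_1\,dm<\infty$. Such a map is determined by its coefficients at the edges $(e,t)$, $t\in T$. This identifies $\mathcal C$ with $\mathcal E_1^{\,T}$ and $\mathcal C_{\rm int}$ with $L^1(\Omega)^T$. Proposition \ref{vanishing} and Step 1 give
\begin{equation}\label{both}
H^1(\Gamma,\mathcal C)=0\quad\text{ and }\quad H^2(\Gamma,\mathcal C_{\rm int})=0.
\end{equation}

Choose any measurable $\Lambda$-equivariant map $\theta_0:\Omega\to\Lambda$, and define $b:\Gamma\to\mathcal C$ by
$$b_\gamma(\omega)=q\big(\theta_0(\omega),\theta_0(\gamma^{-1}\omega)\big).$$
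By Theorem \ref{mineyev}(1), the norm of $(b_\gamma+\gamma b_{\gamma'}-b_{\gamma\gamma'})(\omega)$ is uniformly bounded. Since $m(X)<\infty$, the coboundary of $b$ is a $2$-cocycle with values in $\mathcal C_{\rm int}$. By the second equality in \eqref{both}, there is $b':\Gamma\to\mathcal C_{\rm int}$ such that $b-b'$ is a $1$-cocycle. By the first, there is $\xi\in\mathcal C$ such that
\begin{equation}\label{decomposition}
b_\gamma(\omega)=b'_\gamma(\omega)+\xi(\gamma^{-1}\omega)-\xi(\omega)\quad\text{ for all }\gamma\in\Gamma.
\end{equation}

\subsection{Step 3} We use $\xi$ to change the fundamental domain.

For a $1$-Lipschitz function $\phi:\Lambda\to\mathbb R$, let $d\phi\in\ell^\infty(\Lambda\times T)$ be its coboundary and put
$$E_\omega(\phi)=\phi(\theta_0(\omega))-\langle d\phi,\xi(\omega)\rangle.$$
Since $\langle d\phi,q(a,a')\rangle=\phi(a')-\phi(a)$, equation \eqref{decomposition} gives
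\begin{equation}\label{difference}
E_{\gamma^{-1}\omega}(\phi)-E_\omega(\phi)=\langle d\phi,b'_\gamma(\omega)\rangle.
\end{equation}
Define $f_\omega(a)=\sup_\phi|\phi(a)-E_\omega(\phi)|$, where $\phi$ ranges over the $1$-Lipschitz functions. This is at most $d(a,\theta_0(\omega))+\|\xi(\omega)\|_1$. It is measurable in $\omega$, because it suffices to take a countable set of functions $\phi$ which is dense for pointwise convergence. Taking $\phi=d(\cdot,a')$ shows that $f_\omega(a)+f_\omega(a')\ge d(a,a')$. Thus $\omega\mapsto f_\omega$ is a $\Lambda$-equivariant map to $\mathcal M(\Lambda)$. By \eqref{difference} and Lemma \ref{retraction},
$$\|\bar f_{\gamma^{-1}\omega}-\bar f_\omega\|_\infty\le\|f_{\gamma^{-1}\omega}-f_\omega\|_\infty\le\|b'_\gamma(\omega)\|_1.$$

For $\omega\in X$ choose measurably $\theta(\omega)\in\Lambda$ with $\bar f_\omega(\theta(\omega))\le R$, and extend $\theta$ equivariantly to $\Omega$. This inequality then holds on all of $\Omega$. Consequently,
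$$d(\theta(\omega),\theta(\gamma^{-1}\omega))\le\bar f_\omega(\theta(\omega))+\bar f_\omega(\theta(\gamma^{-1}\omega))\le2R+\|b'_\gamma(\omega)\|_1.$$
The right side is integrable over $X$, which proves \eqref{integrable}.\qed

\section{From integrable couplings to isometries}

The aim of this section is the following special case of Theorem \ref{A}.

\begin{theorem}\label{taut}
Let $\Gamma,\Lambda<G^\circ$ be torsion-free cocompact lattices and let $\Omega$ be an ME coupling of $\Gamma$ with $\Lambda$. Then there is a measurable map $\omega\mapsto F_\omega\in G$ such that $F_{\gamma\lambda\omega}=\lambda F_\omega\gamma^{-1}$ for all $\gamma\in\Gamma$ and $\lambda\in\Lambda$.
\end{theorem}

\begin{notation}
Let $K$ and $L$ be the triangulations of $\HH$ lifted from smooth triangulations of $\Gamma\backslash\HH$ and $\Lambda\backslash\HH$. The group $\Gamma\times\Lambda$ acts on $K$ through $\Gamma$ and on $L$ through $\Lambda$. In this section, the unqualified words ``invariant'' and ``equivariant'' refer to $\Gamma\times\Lambda$, and all families indexed by $\Omega$ are measurable.

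Let $K_k$ and $L_k$ be the sets of $k$-simplices, oriented invariantly and so that the $n$-simplices are positive. Let $\bar K_k$ and $\bar L_k$ be finite sets of orbit representatives. We regard $K$ and $L$ as subcomplexes of the full simplicial complex on the vertex set $V=K_0\sqcup L_0$. If measures $\mu_v\in\mathcal P$ are attached to the vertices of a simplex $\sigma=[v_0,\dots,v_n]$, we write $\Vol(\mu_\sigma)=\Vol(\mu_{v_0},\dots,\mu_{v_n})$.
\end{notation}

We record two identities. If $\varphi\ge0$ is an invariant function on $\Omega\times K_k\times L_k$, then
\begin{equation}\label{transport}
\int_X\sum_{\sigma\in\bar K_k}\sum_{\tau\in L_k}\varphi(\omega,\sigma,\tau)\,dm=\int_Y\sum_{\tau\in\bar L_k}\sum_{\sigma\in K_k}\varphi(\omega,\sigma,\tau)\,dm,
\end{equation}
because both sides are integrals over a fundamental domain for $\Gamma\times\Lambda$. This extends to real $\varphi$ when the integrals converge absolutely. Next, let $(p_\omega)$ be an invariant family of $(n-1)$-cochains on $K$ with $\int_X|p_\omega(\sigma)|\,dm<\infty$ for every $\sigma$. Then
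\begin{equation}\label{stokes}
\int_X\sum_{\sigma\in\bar K_n}p_\omega(\partial\sigma)\,dm=0,
\end{equation}
because $\int_Xp_\omega\,dm$ descends to a cochain on the closed oriented manifold $\Gamma\backslash\HH$.

\subsection{The degree of a coupling}
The next proposition is the only place where Theorem \ref{C} is used. It is a version of the transfer of the fundamental class in \cite{BFS13b}.

\begin{proposition}\label{degree}
There is an invariant function $\deg:\Omega\to\mathbb R$, integrable over $Y$, such that every uniformly bounded invariant family $(c_\omega)$ of alternating $n$-cocycles on $V$ satisfies
$$\int_X\sum_{\sigma\in\bar K_n}c_\omega(\sigma)\,dm=\int_Y\deg(\omega)\sum_{\tau\in\bar L_n}c_\omega(\tau)\,dm.$$
\end{proposition}

\begin{proof}
Consider equivariant families $(f_\omega)$ of linear maps from the $k$-chains of $K$ to chains on $V$. Such a family may be prescribed freely on $X\times\bar K_k$. Call it integrable if $\int_X\|f_\omega\sigma\|_1\,dm<\infty$ for all $\sigma\in\bar K_k$, and hence for all $\sigma\in K_k$.

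We first construct an integrable family of chain maps $f_\omega$ from $K$ to $L$. By Theorem \ref{C} and Example \ref{example}, there is $\theta$ satisfying \eqref{integrable}. Fix $v'\in L_0$ and put $f_\omega(\gamma v)=\theta(\gamma^{-1}\omega)v'$ for $v\in\bar K_0$ and $\gamma\in\Gamma$. Send each edge to a shortest edge path between the images of its endpoints. This is integrable by \eqref{integrable}. For a simplex $\sigma$ of dimension at least $2$, let $f_\omega\sigma$ be a filling of $f_\omega\partial\sigma$ of norm at most $2C\|f_\omega\partial\sigma\|_1$, as provided by Theorem \ref{mineyev}(2). Rational fillings of a rational cycle are dense among its real fillings. So all choices can be made from a countable set, and hence measurably. Integrability follows by induction on the dimension.

Next, for $\omega\in X$ and $\sigma\in\bar K_k$, define $T_\omega\sigma$ inductively as the cone, from a vertex of $\sigma$, over the cycle $f_\omega\sigma-\sigma-T_\omega\partial\sigma$. Coning does not increase the norm. So $(T_\omega)$ is an integrable family of maps to chains on $V$, and $\partial T_\omega+T_\omega\partial=f_\omega-{\rm id}$.

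By \eqref{transport}, for every $\tau\in L_k$ the sum $\sum_{\sigma\in K_k}|\langle f_\omega\sigma,\tau\rangle|$ is finite almost everywhere and integrable over $Y$. Thus $z_\omega=\sum_{\sigma\in K_n}f_\omega\sigma$ is a well defined $n$-chain on $L$, possibly of infinite support. Its boundary is $\sum_{\sigma\in K_n}f_\omega\partial\sigma$. This vanishes, since it converges absolutely at each simplex of $L$ and each element of $K_{n-1}$ occurs twice with opposite signs. As $L$ triangulates a connected oriented manifold, all coefficients of $z_\omega$ are equal. Their common value $\deg(\omega)$ is invariant and integrable over $Y$.

Finally, $c_\omega(f_\omega\sigma)-c_\omega(\sigma)=c_\omega(T_\omega\partial\sigma)$. Apply \eqref{stokes} to $p_\omega=c_\omega\circ T_\omega$, and then \eqref{transport} to $\langle f_\omega\sigma,\tau\rangle c_\omega(\tau)$. We get
\[\int_X\sum_{\sigma\in\bar K_n}c_\omega(\sigma)\,dm=\int_X\sum_{\sigma\in\bar K_n}c_\omega(f_\omega\sigma)\,dm=\int_Y\deg(\omega)\sum_{\tau\in\bar L_n}c_\omega(\tau)\,dm.\qedhere\]
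\end{proof}

\subsection{Natural maps}
The action $\Gamma\car(\partial\HH,\nu_o)$ is amenable, and so is its product with $\Omega/\Lambda$. The fixed point property of amenable actions \cite[Section 4.3]{Zi84} gives a measurable map $\kappa:\Omega\times\partial\HH\to{\rm Prob}(\partial\HH)$ such that $\kappa(\gamma\lambda\omega,\gamma\zeta)=\lambda\kappa(\omega,\zeta)$ almost everywhere. For $s\in\HH$ put
$$\mu_{\omega,s}=\int\kappa(\omega,\zeta)\,d\nu_s(\zeta).$$
Then $\mu_{\gamma\lambda\omega,\gamma s}=\lambda\mu_{\omega,s}$.

\begin{lemma}\label{atomless}
For almost every $\omega$, all the measures $\mu_{\omega,s}$ are atomless.
\end{lemma}

\begin{proof}
For fixed $\omega$ these measures are mutually equivalent. The mass $a_{\omega,\eta}(s)=\mu_{\omega,s}(\{\eta\})$ of an atom is continuous in $s$. Let $\mathsf A$ be the operator of averaging over balls of radius $1$ in $\HH$. By rotational invariance, $\nu_s$ is the average of the $\nu_t$ over such a ball centered at $s$. Hence $\mathsf Aa_{\omega,\eta}=a_{\omega,\eta}$. The bounded invariant function $r_\omega(s)=\sum_\eta a_{\omega,\eta}(s)^2$ therefore satisfies
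$$\mathsf Ar_\omega(s)-r_\omega(s)=\sum_\eta\mathsf A\big((a_{\omega,\eta}-a_{\omega,\eta}(s))^2\big)(s).$$
The function $\int_Xr_\omega\,dm$ descends to $\Gamma\backslash\HH$, where $\mathsf A$ preserves integrals. So the right side vanishes for almost every $(\omega,s)$. It follows that, for almost every $\omega$, the atomic part $\alpha_\omega$ of $\mu_{\omega,s}$ does not depend on $s$. Then $\alpha_{\gamma\lambda\omega}=\lambda\alpha_\omega$, and $\int_Y\alpha_\omega\,dm$ is a finite $\Lambda$-invariant measure on $\partial\HH$. Since $\Lambda$ is non-elementary, this measure is zero.
\end{proof}

Define $F_\omega(s)=\bary(\mu_{\omega,s})$, so that $F_{\gamma\lambda\omega}=\lambda F_\omega\gamma^{-1}$. Lemma \ref{jacobian} applies with $Z=(\partial\HH,\nu_o)$ and $u_s(\zeta)=e^{-hB_\zeta(s)/2}$. Since $|dB_\zeta|=1$, we have $\sum_i\|du(a_i)\|^2=h^2/4$ for every orthonormal basis $(a_i)$ of $T_s\HH$. Thus $F_\omega$ is smooth, and
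\begin{equation}\label{natural}
|\Jac F_\omega(s)|\le1,\text{ with equality only if }d_sF_\omega\text{ is an isometry.}
\end{equation}
Let $\mathcal D$ be the union of the simplices in $\bar K_n$.

\begin{lemma}\label{comparison}
For every invariant function $g:\Omega\to\mathbb R$ which is integrable over $X$,
$$\int_Xg(\omega)\sum_{\sigma\in\bar K_n}\Vol(\mu_{\omega,\sigma})\,dm=\int_Xg(\omega)\Big(\int_{\mathcal D}F_\omega^*\vol\Big)\,dm.$$
Moreover, $\sum_{\sigma\in\bar K_n}\Vol(\nu_\sigma)=\vol(\Gamma\backslash\HH)$.
\end{lemma}

\begin{proof}
If $s$ has barycentric coordinates $t=(t_i)$ in a simplex of $K$ with vertices $v_i$, and $0\le r\le\pi/2$, put
$$H_\omega(r,s)=\bary\Big(\cos^2(r)\,\mu_{\omega,s}+\sin^2(r)\sum_i\frac{t_i^2}{|t|^2}\,\mu_{\omega,v_i}\Big).$$
On each prism $[0,\pi/2]\times\sigma$, Lemma \ref{jacobian} applies with the unit vector $(\cos(r)u_s,\sin(r)t/|t|)$, which does not depend on $\omega$. Hence $H_\omega$ is smooth there, and $H_\omega^*\vol$ is bounded uniformly in $\omega$. Integrating this form over the prisms of the $(n-1)$-simplices gives a bounded invariant family of cochains $p_\omega$. By Stokes' theorem,
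$$\Vol(\mu_{\omega,\sigma})-\int_\sigma F_\omega^*\vol=p_\omega(\partial\sigma)\quad\text{ for all }\sigma\in K_n.$$
The first assertion follows by applying \eqref{stokes} to $g(\omega)p_\omega$. The second follows from the same argument with $\nu_s$ in place of $\mu_{\omega,s}$, since $\bary(\nu_s)=s$.
\end{proof}

\subsection{Proof of Theorem \ref{taut}}
Exchanging the roles of $\Gamma$ and $\Lambda$ in the previous subsection gives measures $\mu'_{\omega,s}$, maps $F'_\omega$ and a domain $\mathcal D'$. We apply Proposition \ref{degree} to two families of cocycles.

First attach $\nu_v$ to each $v\in K_0$ and $\mu'_{\omega,v}$ to each $v\in L_0$. An element $(\gamma,\lambda)$ translates all these measures by $\gamma$. So $\Vol$ defines a bounded invariant family of cocycles on $V$. Proposition \ref{degree}, Lemma \ref{comparison} and \eqref{natural} give
$$m(X)\vol(\Gamma\backslash\HH)=\int_Y\deg(\omega)\Big(\int_{\mathcal D'}(F'_\omega)^*\vol\Big)\,dm\le\vol(\Lambda\backslash\HH)\int_Y|\deg|\,dm.$$
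Next attach $\mu_{\omega,v}$ to each $v\in K_0$ and $\nu_v$ to each $v\in L_0$, and multiply the resulting cocycle by the sign of $\deg(\omega)$. In the same way,
$$\vol(\Lambda\backslash\HH)\int_Y|\deg|\,dm\le\int_X\Big(\int_{\mathcal D}|\Jac F_\omega|\vol\Big)\,dm\le m(X)\vol(\Gamma\backslash\HH).$$
All these inequalities are therefore equalities. By equivariance and continuity, $|\Jac F_\omega|=1$ on all of $\HH$ for almost every $\omega$. By \eqref{natural}, $F_\omega$ is then a local isometry. Since $\HH$ is complete and simply connected, $F_\omega\in G$.\qed

\section{Proofs of Theorem \ref{A} and Corollaries \ref{B} and \ref{D}}

We use the following standard fact; compare the strong ICC property in \cite{BFS13a}.

\begin{lemma}\label{icc}
Let $\Gamma<G$ be a lattice which acts on a finite measure space $Z$, preserving the measure. If $\psi:Z\to G$ is measurable and $\psi(\gamma z)=\gamma\psi(z)\gamma^{-1}$ for all $\gamma\in\Gamma$, then $\psi=e$ almost everywhere.
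\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$ be loxodromic. By Poincar\'e recurrence, for almost every $z$ there are integers $k_i\to\infty$ such that $\gamma^{-k_i}\psi(z)\gamma^{k_i}$ stays in a compact set. The distance between $\psi(z)\gamma^{k_i}o$ and $\gamma^{k_i}o$ is then bounded, so $\psi(z)$ fixes the attracting point of $\gamma$. These points form a countable dense subset of $\partial\HH$. Hence $\psi(z)=e$ for almost every $z$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Assume first that $\Gamma$ is a torsion-free cocompact lattice in $G^\circ$. The quotient of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is an ME coupling of $\Gamma$ with itself. Theorem \ref{taut} gives a measurable map $\Psi:\Omega\times\Omega\to G$ such that
$$\Psi(\gamma_1\lambda\omega_1,\gamma_2\lambda\omega_2)=\gamma_1\Psi(\omega_1,\omega_2)\gamma_2^{-1}.$$
The map $\Psi(\omega_1,\omega_2)\Psi(\omega_2,\omega_3)\Psi(\omega_1,\omega_3)^{-1}$ on $\Omega^3$ is invariant under the diagonal action of $\Lambda$ and under the last two copies of $\Gamma$. The quotient by these actions is identified with $X\times Y\times Y$, which has finite measure. The first copy of $\Gamma$ conjugates the values of the map. By Lemma \ref{icc}, the map equals $e$ almost everywhere.

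By Fubini's theorem we can choose $\omega_3$ so that $\Phi=\Psi(\cdot,\omega_3)$ satisfies
$$\Psi(\omega_1,\omega_2)=\Phi(\omega_1)\Phi(\omega_2)^{-1}\quad\text{ and }\quad\Phi(\gamma\omega)=\gamma\Phi(\omega)$$
almost everywhere. The $\Lambda$-invariance of $\Psi$ now shows that $\Phi(\lambda\omega)^{-1}\Phi(\omega)$ is almost everywhere equal to a constant $\rho(\lambda)$. Then $\rho$ is a homomorphism and $\Phi$ has the required equivariance.

Let $C\subset G$ be compact. Each $\Gamma$-orbit meets $\Phi^{-1}(C)$ in at most $|\Gamma\cap CC^{-1}|$ points, so $\Phi^{-1}(C)$ has finite measure. Choose $C$ such that $W=X\cap\Phi^{-1}(C)$ is not null. For compact $C'\subset G$, the sets $\lambda W$ with $\rho(\lambda)\in C'$ are disjoint and contained in $\Phi^{-1}(CC'^{-1})$. So there are only finitely many such $\lambda$. Thus $\rho$ has finite kernel and discrete image.

The map $\Omega/\Lambda\to G/\rho(\Lambda)$ induced by $\Phi$ yields a non-zero finite $\Gamma$-invariant measure $\pi$ on $G/\rho(\Lambda)$. The measure $\int_{G/\Gamma}g\pi\,dg$ is finite and $G$-invariant. Hence $\rho(\Lambda)$ is a lattice.

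Now let $\Gamma<G$ be any lattice. By \cite{Bo63} there is a torsion-free cocompact lattice $\Gamma_1<G^\circ$. Let $\Gamma$ act on $G\times\Omega$ by $\gamma(g,\omega)=(g\gamma^{-1},\gamma\omega)$. The quotient is an ME coupling of $\Gamma_1$ with $\Lambda$. The case already proved gives $\rho$ and an equivariant map $\Phi_1$ on this quotient. The map $\phi(g,\omega)=g^{-1}\Phi_1(g,\omega)$ satisfies
$$\phi(\gamma_1g\gamma^{-1},\gamma\lambda\omega)=\gamma\,\phi(g,\omega)\,\rho(\lambda)^{-1}\quad\text{ for all }\gamma_1\in\Gamma_1,\ \gamma\in\Gamma,\ \lambda\in\Lambda.$$
Apply Lemma \ref{icc} to $\phi(g,\omega)\phi(g',\omega)^{-1}$, defined on $(\Gamma_1\backslash G)^2\times\Omega/\Lambda$. It shows that $\phi$ essentially does not depend on $g$, and so defines the required map $\Phi$.\qed

\subsection{Proof of Corollary \ref{B}}
The group $H$ has finite index in ${\rm Aut}(H)$. Lattices in ${\rm Aut}(H)$ are measure equivalent to each other and to their extensions with finite kernel, which gives one implication. The converse is Furman's theorem \cite{Fu99a} when $H$ has rank at least two. If $H$ has rank one, its symmetric space has dimension at least three and isometry group ${\rm Aut}(H)$, so Theorem \ref{A} applies.\qed

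\subsection{Proof of Corollary \ref{D}}
By \cite{PV14}, $L^\infty(Z)$ is the only Cartan subalgebra of $L^\infty(Z)\rtimes\Gamma$ up to unitary conjugacy. An isomorphism of the crossed products therefore implies that the actions are orbit equivalent. So under either assumption there is an ME coupling $\Omega$ with $\Omega/\Lambda\cong Z$ and $\Omega/\Gamma\cong Z'$ \cite{Fu99b}.

Let $\rho$ and $\Phi$ be given by Theorem \ref{A}. The bijection $(g,\omega)\mapsto(g\Phi(\omega),\omega)$ of $G\times\Omega$ preserves the measure and commutes with left translations by $G$. It conjugates the action $(g,\omega)\mapsto(g\gamma^{-1},\gamma\lambda\omega)$ of $\Gamma\times\Lambda$ to the action $(g,\omega)\mapsto(g\rho(\lambda)^{-1},\gamma\lambda\omega)$. The quotients by these two actions are $(G\times Z)/\Gamma$ and $(G\times Z')/\Lambda$.\qed

\end{document}
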